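\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\area}{area}
\newcommand{\p}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Zp}{\mathbf{Z}^{+}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\vb}{\mathrm{vec}}

\title{Shuffle theorems and the canonical basis of the elliptic Hall algebra}
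\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Schiffmann's canonical basis of the elliptic Hall algebra descends to the representation on symmetric functions. For every real $\theta\ge0$, a canonical basis element truncated at slope $1/\theta$ sends $1$ either to zero or to a member of a basis $\{B^\theta_\lambda\}$. For $\theta=0$ this is the Schur basis. Up to monomials, the other bases contain all the functions $\nabla^m s_\lambda$ and $s_\nu[-MX^{m,n}]\cdot1$. Consequently, the Schur coefficients in the rational shuffle theorem and the Loehr--Warrington formula are inverse Kazhdan--Lusztig polynomials for vector bundles on an elliptic curve, and those attached to torus links and convex curves are explicit sums of such polynomials. We also obtain Littlewood--Richardson positivity at every positive rational slope. The key step is the vanishing of a character sum over extensions of a stable bundle.
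\end{abstract}

\maketitle

\section{Introduction}
\subsection{Overview}

The \emph{elliptic Hall algebra} of Burban and Schiffmann~\cite{BS12} acts on the ring $\Lambda$ of symmetric functions \cite{FT11,SV13}. It contains an operator $f[-MX^{m,n}]$ for each $f\in\Lambda$ and each coprime pair $(m,n)$, where $M=(1-q)(1-t)$. A \emph{shuffle theorem} is a combinatorial formula for the image of $1$ under an element of this algebra. Carlsson and Mellit~\cite{CM18} proved the original one, for $\nabla e_k$, and Mellit~\cite{Mel21} treated $e_k[-MX^{m,n}]\cdot1$. Blasiak, Haiman, Morse, Pun and Seelinger treated paths under any line~\cite{BHMPS23} and the Loehr--Warrington functions $s_\nu[-MX^{m,n}]\cdot 1$~\cite{BHMPS25}. Kim and Oh~\cite{KO26} treated $e_{(1^k)}[-MX^{m,n}]\cdot1$.

These theorems compute one family at a time. They do not say what distinguishes these vectors, or the Schur basis in which one expands them, from the point of view of the algebra.

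For quantum groups, such questions are answered by the canonical basis: each of its elements sends a highest weight vector to a canonical basis vector or to zero~\cite{Lus91}. Varagnolo and Vasserot~\cite{VV99} conjectured the analogue for the Hall algebra of a cyclic quiver acting on Fock space, and Schiffmann~\cite{Sch00} proved it. Kazhdan--Lusztig theory also underlies the Schur positivity of LLT polynomials \cite{LT00,GH07}. It enters the shuffle theorems only one summand at a time, and in only one of the two parameters.

Schiffmann~\cite{Sch12} constructed a canonical basis of the elliptic Hall algebra from intersection cohomology, and he expected its two-parameter Kazhdan--Lusztig polynomials to have a role in combinatorics. We show that this basis is compatible with the action on $\Lambda$, and that it produces the functions above.

Let $\Zp=\{(x,y)\in\mathbb Z^2: x>0,\text{ or }x=0<y\}$. A \emph{convex path} $\p$ is a finite multiset of vectors in $\Zp$, its \emph{edges}, drawn from the origin in order of weakly decreasing slope. The edges parallel to a primitive vector $(m,n)$ are $\nu_1(m,n),\nu_2(m,n),\dots$ for a partition $\nu$. For $m>0$ put
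\[
 \mathsf S^{m,n}_\nu=(qt)^{|\nu|(m-1)/2}\,s_\nu[-MX^{m,n}].
\]
The \emph{standard element} $\beta_\p$ acts as the product of these operators, with the steepest on the left. The \emph{canonical element} is a series
\[
 \bb_\p=\sum_\bq P_{\p,\bq}\,\beta_\bq ,
\]
and we call the $P_{\p,\bq}$ the \emph{elliptic Kazhdan--Lusztig polynomials}. Precise definitions are in Section~\ref{Sec: pre}.

Fix a real number $\theta\ge0$. A path is \emph{$\theta$-admissible} if every edge $(x,y)$ has $y\ge0$ and $x>\theta y$. It is \emph{$\theta$-tight} if moreover $x=\lfloor\theta y\rfloor+1$ for every edge. Let $\lambda(\p)$ be the partition formed by the nonzero heights $y$ of the edges. Let $\bb^\theta_\p$ be the finite sum obtained from $\bb_\p$ by keeping only the $\theta$-admissible $\bq$.

\begin{thm}\label{thm: main}
For every $\theta\ge0$ there is a basis $\{B^\theta_\lambda\}$ of $\Lambda$ such that, for every $\theta$-admissible path $\p$,
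\begin{equation}\label{eq: main}
 \bb^\theta_\p\cdot1=\begin{cases}B^\theta_{\lambda(\p)}&\text{if $\p$ is $\theta$-tight},\\ 0&\text{otherwise.}\end{cases}
\end{equation}
For coprime $m,n\ge1$, let $B^{m/n-}_\lambda$ be the value of $B^\theta_\lambda$ for $\theta$ slightly less than $m/n$. Then:
\begin{enumerate}
\item $B^0_\lambda=s_{\lambda'}$ and $B^{\theta+1}_\lambda=(qt)^{|\lambda|/2}\,\nabla B^\theta_\lambda$.
\item $\mathsf S^{m,n}_\nu\cdot1=B^{m/n-}_{(n\nu_1,n\nu_2,\dots)}$.
\item The matrix entries of $\mathsf S^{m,n}_\nu$ in the basis $\{B^{m/n-}_\lambda\}$ are invariant under $(q,t)\mapsto(q^{-1},t^{-1})$. They are nonnegative integer combinations of the terms $(-1)^{a+b}q^at^b$ with $a,b\in\frac12\mathbb Z$ and $a+b\in\mathbb Z$.
\end{enumerate}
\end{thm}

For $(m,n)=(1,1)$ we have $B^{1-}_\lambda=\nabla s_\lambda$, and the entries in (3) are the Littlewood--Richardson coefficients. For irrational $\theta$, the one-row element $B^\theta_{(d)}$ is a signed monomial times the function in the shuffle theorem for the line from $(0,d)$ to $(\theta d,0)$; see Section~\ref{subsec: convex}.

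\subsection{Connection to Knot Homology}

By~\cite{KO26}, the Khovanov--Rozansky superpolynomial of the torus link $T(km,kn)$ is a specialization of $e_{(1^k)}[-MX^{m,n}]\cdot1$. Models of this function in terms of affine Springer fibers are studied in \cite{BHM26,KO26b}. Galashin and Lam~\cite{GL23} attach superpolynomials to more general curves by means of the Negu\c{t} elements $D_\ba$~\cite{Neg14}. Theorem~\ref{thm: main} gives one Kazhdan--Lusztig formula for all these functions when the curve is convex.

Let $(Q_{\p,\bq})$ be the inverse of the matrix $(P_{\p,\bq})$. For $\p$ ending at $(l,d)$ and $\lambda\vdash d$, put $Q_{\p,\lambda}=Q_{\p,\bq}$ with $\bq=((1,\lambda_1),\dots,(1,\lambda_l))$. Put $Q_{\p,\lambda}=0$ if $\lambda$ has more than $l$ parts. Write $v=-(qt)^{1/2}$.

\begin{corollary}\label{cor: KL}
For every convex path $\p$ without vertical edges,
\begin{equation}\label{eq: KL}
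 \beta_\p\cdot1=\sum_\lambda Q_{\p,\lambda}\,s_{\lambda'}.
\end{equation}
In particular, the following hold.
\begin{enumerate}
\item Let $f^\nu$ count standard tableaux of shape $\nu$, and let $\nu(m,n)$ be the path with edges $\nu_i(m,n)$. Then
\[
 e_{(1^k)}[-MX^{m,n}]\cdot1=(qt)^{-k(m-1)/2}\sum_{\nu\vdash k}\ \sum_{\lambda\vdash kn}f^\nu\,Q_{\nu(m,n),\lambda}\,s_{\lambda'}.
\]
\item Let $g:[0,l]\to\mathbb R$ be concave, with $g(0)=0$ and $g(l)\ge d$. Define $\ba\in\mathbb Z^l$ by $a_1+\dots+a_l=d$ and $a_1+\dots+a_i=\lfloor g(i)\rfloor+1$ for $0<i<l$. Put $c(\ba)=\sum_{i<j}(a_i-a_j)$. Then
\[
 D_\ba\cdot1=(-1)^{l-1}v^{-c(\ba)}\sum_\p\sum_{\lambda\vdash d}v^{2\area(\p)}\,Q_{\p,\lambda}\,s_{\lambda'}.
\]
Here $\p$ runs over the convex paths to $(l,d)$ that lie weakly below $g$ and have no two parallel edges, and $\area(\p)$ is the area between $\p$ and its chord.
\end{enumerate}
\end{corollary}

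Read in the other direction, (1) and \cite[Theorem 1.1]{KO26} compute a sum of inverse elliptic Kazhdan--Lusztig polynomials in terms of cyclic parking functions. For torus knots we also get a positivity theorem in every admissible basis. Its case $\theta=0$ is the known Schur positivity of the coprime rational shuffle theorem.

\begin{corollary}\label{cor: knots}
For coprime $m,n\ge1$ and $0\le\theta<m/n$, the coefficients of $e_1[-MX^{m,n}]\cdot1$ in the basis $\{B^\theta_\lambda\}$ lie in $\mathbb N[q^{\pm1/2},t^{\pm1/2}]$.
\end{corollary}

These results do not decide for which curves the superpolynomial of \cite{GL23} equals the Khovanov--Rozansky superpolynomial.

\subsection{Main Ideas: Rotations and Character Sums}

A Fourier--Mukai transform turns truncation at slope $1/\theta$ into the natural boundary of the category of coherent sheaves. After this rotation, the vector $1$ is attached to a stable bundle $S$ of some rank $a$. In Section~\ref{Sec: vanishing} we show, by a character sum over iterated extensions of $S$, that constant functions of rank greater than $a$ act by zero. Positivity of the structure constants then forces every canonical element with an edge of rank greater than $a$ to act by zero. In Section~\ref{Sec: proof} we count the survivors and find exactly one for each partition.

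The character sum is of Gelfand--Graev type. It is an elementary substitute for the singular support arguments used for Eisenstein sheaves and Whittaker coefficients \cite{Lau90,FR22}. The identity $B^0_\lambda=s_{\lambda'}$ is modelled on the Casselman--Shalika formula for compactified Eisenstein series \cite{Lau90,BG02}. The closest earlier link between this geometry and $\Lambda$ is the construction of Macdonald polynomials from Eisenstein series by Schiffmann and Vasserot~\cite{SV11}. Slope-dependent bases of $\Lambda$ also arise from the Hilbert scheme \cite{GN17,Hik20}; see Section~\ref{subsec: further}.

\section{Preliminaries}\label{Sec: pre}
\subsection{Symmetric functions}

Let $R=\mathbb C[q^{\pm1/2},t^{\pm1/2}]$, graded by $\deg q=\deg t=1$, and let $R_{>0}$ be the span of the monomials of positive degree. The \emph{bar involution} inverts $q^{1/2}$ and $t^{1/2}$. The only bar-invariant element of $R_{>0}$ is $0$. Let $R^+$ be the $\mathbb N$-span of the terms $(-1)^{a+b}q^at^b$ with $a+b\in\mathbb Z$. It is closed under products, and a sum of its elements vanishes only if each summand does.

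We take $\Lambda$ over the fraction field of $R$ and use the conventions of \cite[\S3]{BHMPS23}. For $f$ of degree $k$, the operator $f[-MX^{m,n}]$ raises degree by $kn$. The operators $f[-MX^{0,1}]$ and $f(X^{0,-1})$ are multiplication by $f$ and its adjoint $f^\perp$. Also $\nabla f(X^{m,n})\nabla^{-1}=f(X^{m+n,n})$. We will use the formulas
\begin{equation}\label{eq: basic}
 f[-MX^{N,1}]\cdot1=\nabla^Nf,\qquad f(X^{N,-1})=\nabla^{-N}f^\perp\nabla^N,\qquad f[-MX^{1,0}]\cdot1=\langle f,e_k\rangle .
\end{equation}

Put $D_a=p_1[-MX^{1,a}]$, $\Omega=\sum_{k\ge0}h_k$, and
\[
 Z(z)=\frac{(1-qz)(1-tz)}{(1-z)(1-qtz)}.
\]
The vertex operator formula for $D_a$ in \cite[\S3.3]{BHMPS23} gives
\begin{equation}\label{eq: vertex}
 \omega(D_{d_1}\cdots D_{d_l}\cdot1)=\langle z^0\rangle\ z_1^{d_1}\cdots z_l^{d_l}\prod_i\Omega[X/z_i]\prod_{i<j}Z(z_i/z_j)^{-1}.
\end{equation}
For $\ba\in\mathbb Z^l$ and $\mathbf n\in\mathbb N^{l-1}$, let $\ba[\mathbf n]$ be the vector obtained by increasing the $i$-th partial sum of $\ba$ by $n_i$ for each $i<l$. Note that $c(\ba[\mathbf n])=c(\ba)+2|\mathbf n|$. The \emph{Negu\c{t} element} is the operator
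\begin{equation}\label{eq: Negut}
 D_\ba=\sum_{\mathbf n}(qt)^{|\mathbf n|}D_{\ba[\mathbf n]_1}\cdots D_{\ba[\mathbf n]_l}.
\end{equation}

\subsection{Elliptic Hall algebra}

Fix an ordinary elliptic curve $E$ over a finite field $\Bbbk$, with Frobenius eigenvalues $\sigma,\bar\sigma$. Choose square roots of them with product $|\Bbbk|^{1/2}$. We specialize $q=\sigma^{-1}$ and $t=\bar\sigma^{-1}$, so that $v=-|\Bbbk|^{-1/2}$. Over the extension of degree $r$ we use the $r$-th powers of the chosen square roots. Since $\sigma$ and $\bar\sigma$ are multiplicatively independent, an element of $R$ is determined by these specializations.

The \emph{class} of a coherent sheaf is $(\text{rank},\text{degree})\in\Zp$. For functions $h,h'$ on sheaves of classes $\alpha,\alpha'$, the Hall product is
\[
 (hh')(F)=v^{\det(\alpha,\alpha')}\sum_{F'\subset F}h(F')\,h'(F/F').
\]
Let $\one_\alpha$, $\one^\vb_\alpha$ and $\one^\sst_\alpha$ be the indicator functions of all sheaves, of vector bundles, and of semistable sheaves of class $\alpha$. Burban and Schiffmann~\cite{BS12} define an $R$-algebra $\HH$ which specializes to the algebra generated by the $\one_\alpha^\sst$. For each primitive $\x\in\Zp$, the rule $h_k\mapsto\one^\sst_{k\x}$ defines an algebra map $S_\x$ from symmetric functions to $\HH$.

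For a convex path $\p$, let $\beta_\p$ be the product of the $S_\x(s_\nu)$ in order of decreasing slope, where the edges parallel to $\x$ are the $\nu_i\x$. The $\beta_\p$ form a basis of $\HH$ and of each specialization, so identities in $\HH$ can be checked over the extensions of $\Bbbk$. The function $\beta_\p$ is supported on sheaves whose Harder--Narasimhan polygon is $\p$.

In each class, only finitely many paths have all slopes above a given bound. The completion $\widehat\HH$ allows infinite sums of the $\beta_\p$ in each class, and its multiplication is continuous \cite[\S2.1]{Sch12}. It contains $\one_\alpha$ and $\one^\vb_\alpha$.

\begin{thm}[\cite{BS12,FT11,SV13}]\label{thm: rotation}
Let $\gamma\in SL_2(\mathbb Z)$, and suppose that $\bu=\gamma(1,0)$ has positive rank. There is a representation $\rho_\gamma$ of $\HH$ on $\Lambda$ in which elements of class $\alpha$ raise degree by $\det(\bu,\alpha)$, and
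\[
 \rho_\gamma\bigl(S_{\gamma(m,n)}(s_\nu)\bigr)=\mathsf S^{m,n}_\nu
\]
whenever $(m,n)$ is primitive, $m>0$ and $\gamma(m,n)\in\Zp$.
\end{thm}

We explain the normalization. In the generators of \cite{BS12} one has $S_\x(p_k)=(1-q^k)(1-t^k)v^{-k}u_{k\x}$. We place the subsheaf on the left, opposite to \cite{BS12}; this matches the transposition of indices in the dictionary of \cite[\S3.2]{BHMPS23}. The representation $\rho_1$ is the action of \cite[\S3.3]{BHMPS23}, rescaled by $(qt)^{x/2}$ in class $(x,y)$. To get $\rho_\gamma$, twist by the action of the universal cover of $SL_2(\mathbb Z)$ from \cite[\S6]{BS12}, using the lift whose winding number vanishes on the sector in the statement.

We write $h\cdot g$ for $\rho_1(h)g$. If $\rho_\gamma(\beta_\p)g\neq0$, the degree of $g$ bounds the last slope of $\p$ from below. Hence $\rho_\gamma$ extends continuously to $\widehat\HH$. In particular,
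\begin{equation}\label{eq: vacuum}
 \rho_\gamma(\beta_\p)1=0\quad\text{if some edge of $\p$ has smaller slope than $\bu$.}
\end{equation}
For $h\in\widehat\HH$ of class $k\bu$, let $\varepsilon_\bu(h)$ be the coefficient of $\beta_{(\bu,\dots,\bu)}=S_\bu(e_k)$ in $h$. By \eqref{eq: basic} and \eqref{eq: vacuum},
\begin{equation}\label{eq: epsilon}
 \rho_\gamma(h)1=\varepsilon_\bu(h).
\end{equation}

\subsection{The canonical basis}

For a path $\p=(\x_1,\dots,\x_r)$ put $\one_\p=\one_{\x_1}\cdots\one_{\x_r}$.

\begin{thm}[Schiffmann~\cite{Sch12}]\label{thm: Schiffmann}
There is a topological basis $\bb_\p=\sum_\bq P_{\p,\bq}\beta_\bq$ of $\widehat\HH$ with the following properties.
\begin{enumerate}
\item $P_{\p,\p}=1$, and $P_{\p,\bq}\in R_{>0}$ for $\bq\ne\p$. In the latter case $P_{\p,\bq}=0$ unless the polygon of $\bq$ is different from that of $\p$ and lies weakly above it.
\item $\bb_{(\alpha)}=\one_\alpha$, and the $\one_\p$ form a topological basis.
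\item $P_{\gamma\p,\gamma\bq}=P_{\p,\bq}$ if $\gamma\in SL_2(\mathbb Z)$ maps all edges of $\p$ and $\bq$ into $\Zp$.
\item $\bb_\p$ specializes to the trace function of a perverse sheaf $\IC_\p$ on the stack of coherent sheaves, supported on the closure of the Harder--Narasimhan stratum of $\p$. These sheaves are geometrically simple and distinct, self-dual, and pure of weight zero. The convolution of two of them is geometrically a locally finite direct sum of shifts of them.
\end{enumerate}
\end{thm}

The support condition in (1) follows from (4) and the semicontinuity of Harder--Narasimhan polygons. The \emph{elliptic Kostka polynomials} of \cite{Sch12} are the coefficients of $\bb_\p$ in a Hall--Littlewood variant of the basis $\{\beta_\bq\}$.

\begin{lem}\label{lem: positive}
The coefficients of $\bb_\p\bb_{\p'}$ in the canonical basis are bar-invariant and lie in $R^+$. The same holds for $\one_\p$, and the coefficient of $\bb_\p$ in $\one_\p$ is $1$.
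\end{lem}

\begin{proof}
Convolution is a normalized smooth pullback followed by a proper pushforward. It therefore preserves purity and self-duality~\cite{BBD82}. The multiplicity space $V^i$ of $\IC_\bq[-i]$ in $\IC_\p\star\IC_{\p'}$ is pure of weight $i$ and dual to $V^{-i}$. Over every extension of $\Bbbk$, the coefficient of $\bb_\bq$ specializes to the alternating trace of Frobenius on these spaces. Different degrees have different weights, so there is no cancellation. Linear independence of characters gives the first claim, and Theorem~\ref{thm: Schiffmann}(2) then gives the second.

A sheaf filtered with successive classes $\x_1,\dots,\x_r$ has polygon weakly above $\p$, with equality only if the graded pieces are semistable. So $\one_\p$ equals $\prod_\x S_\x(h_\nu)$ plus terms with higher polygons. The last claim follows from $\langle h_\nu,s_\nu\rangle=1$.
\end{proof}

\section{Vanishing in large rank}\label{Sec: vanishing}
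\subsection{Filtered sheaves}

A \emph{filtered sheaf} is a chain $A=(0=A_0\subset A_1\subset\dots\subset A_r)$ of coherent sheaves on $E$, with underlying sheaf $A_r$. We compute Ext groups in the abelian category of all diagrams $A_1\to\dots\to A_r$. Filtered sheaves are closed under extensions in it.

\begin{lem}\label{lem: filtered}
Let $A$ and $B$ be filtered sheaves.
\begin{enumerate}
\item $\Ext^j(A,B)$ is finite dimensional, and it vanishes for $j\ge2$.
\item Suppose that $A$ and $B$ have the same underlying sheaf $S$, and that the forgetful map $\Ext^1(A,B)\to\Ext^1(S,S)$ is zero. Then $B_i\subset A_{i-1}$ for $1\le i\le r$.
\end{enumerate}
\end{lem}

\begin{proof}
For a sheaf $G$, let $G\langle i\rangle$ be the filtered sheaf equal to $0$ in steps below $i$ and to $G$ from step $i$ on. The exact functor $G\mapsto G\langle i\rangle$ is left adjoint to the exact functor $B\mapsto B_i$. Hence $\Ext^j(G\langle i\rangle,B)=\Ext^j(G,B_i)$. Since $A$ is an iterated extension of objects $G\langle i\rangle$, this proves (1).

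For (2), put $G=S/A_{i-1}$. The natural morphisms $A\to G\langle i\rangle$ and $B_i\langle i\rangle\to B$ give maps
\[
 \Ext^1(G,B_i)=\Ext^1(G\langle i\rangle,B_i\langle i\rangle)\longrightarrow\Ext^1(A,B)\longrightarrow\Ext^1(S,S),
\]
whose composite is zero. The canonical bundle of $E$ is trivial, so the Serre dual of the composite is the natural map $\Hom(S,S)\to\Hom(B_i,G)$. It sends the identity to $B_i\to S\to S/A_{i-1}$, which must therefore vanish.
\end{proof}

\subsection{A character sum}

\begin{lem}\label{lem: sum}
Let $\bu$ be primitive of rank $a\ge1$, and let $\alpha_1,\dots,\alpha_r\in\Zp$ have sum $k\bu$. If some $\alpha_i$ has rank greater than $a$, then $\varepsilon_\bu(\one_{\alpha_1}\cdots\one_{\alpha_r})=0$.
\end{lem}

\begin{proof}
It is enough to prove this over each finite extension of $\Bbbk$, which we rename $\Bbbk$. Fix a stable bundle $S$ of class $\bu$, an identification $\Ext^1(S,S)=\Bbbk$, and a nontrivial additive character $\psi$ of $\Bbbk$.

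Consider flags $0=G_0\subset G_1\subset\dots\subset G_k=F$ together with isomorphisms $G_j/G_{j-1}\cong S$. Let $\xi_j\in\Bbbk$ be the extension class of $G_{j+1}/G_{j-1}$. For a function $h$ of class $k\bu$, define
\[
 W(h)=\sum\frac{\psi(\xi_1+\dots+\xi_{k-1})\,h(F)}{|\mathrm{Aut}|},
\]
summing over isomorphism classes of such data.

$\bullet$ \emph{$W$ vanishes on the product.}
Up to a power of $v$, the function $\one_{\alpha_1}\cdots\one_{\alpha_r}$ counts filtrations $F_\bullet$ of $F$ with successive classes $\alpha_i$. Such a filtration induces a filtration $S^{(j)}$ on each $G_j/G_{j-1}=S$. Group the terms of $W$ by the tuple $(S^{(1)},\dots,S^{(k)})$. Each group is a sum over the iterated extensions of these filtered sheaves.

Build such an extension one step at a time. Given the filtered sheaf $G_j$, the next step is a class in $\Ext^1(S^{(j+1)},G_j)$, with weight $|\Hom(S^{(j+1)},G_j)|^{-1}$. By Lemma~\ref{lem: filtered}(1), this Ext group surjects onto $\Ext^1(S^{(j+1)},S^{(j)})$. By the same lemma, the total weight $|\Ext^1|/|\Hom|$ depends only on the tuple. So the group contributes a positive constant times
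\[
 \prod_{j=1}^{k-1}\ \sum_{\xi\in\Ext^1(S^{(j+1)},S^{(j)})}\psi(\xi),
\]
where $\psi$ is applied after the forgetful map to $\Ext^1(S,S)$. This product is positive if all the forgetful maps vanish, and it is zero otherwise.

In the first case, Lemma~\ref{lem: filtered}(2) gives $S^{(j)}_i\subset S^{(j+1)}_{i-1}$. Put $r_{ij}=\rk S^{(j)}_i$. Then for every $i$,
\[
 \rk\alpha_i=\sum_{j=1}^k(r_{ij}-r_{i-1,j})=r_{ik}-r_{i-1,1}+\sum_{j=1}^{k-1}(r_{ij}-r_{i-1,j+1})\le a .
\]
This contradicts the hypothesis, so every group contributes zero.

$\bullet$ \emph{$W$ is a nonzero multiple of $\varepsilon_\bu$.}
Both functionals depend only on the restriction to semistable sheaves. So it suffices to compare them on $S_\bu(h_\nu)$ for $\nu\vdash k$, and this function agrees with $\one_{\nu_1\bu}\one_{\nu_2\bu}\cdots$ on semistable sheaves. If $\nu_1\ge2$, then $W$ vanishes on it by the first step, and $\varepsilon_\bu$ gives $\langle h_\nu,e_k\rangle=0$.

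If $\nu=(1^k)$, then $\varepsilon_\bu$ gives $1$, and all contributions to $W$ are nonnegative. Take $S^{(j)}=S\langle k+1-j\rangle$. In a filtered extension of $S^{(j+1)}$ by $S^{(j)}$, step $k-j$ splits the underlying extension. So this tuple contributes a positive amount, and $W\ne0$.
\end{proof}

\subsection{Vanishing of canonical elements}

\begin{proposition}\label{prop: vanishing}
Let $\gamma\in SL_2(\mathbb Z)$, and let $\bu=\gamma(1,0)$ have rank $a\ge1$. If some edge of $\p$ has rank greater than $a$, then $\rho_\gamma(\bb_\p)$ is the zero operator.
\end{proposition}

\begin{proof}
Suppose not. For large $N$, both $\gamma(N,1)$ and $\gamma(N,-1)$ lie in $\Zp$. By \eqref{eq: basic}, the operators in direction $(N,1)$ generate $\Lambda$ from $1$. Those in direction $(N,-1)$ can send any nonzero homogeneous element to a nonzero constant. Hence there are homogeneous $h,h'\in\HH$ such that $\rho_\gamma(h\bb_\p h')1$ is a nonzero constant.

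The class of $h\bb_\p h'$ is then $k\bu$ for some $k$, and $\varepsilon_\bu(h\bb_\p h')\ne0$ by \eqref{eq: epsilon}. Expand $h$ and $h'$ in the basis $\{\one_\bq\}$. We find paths $\bq,\bq'$, possibly empty, with
\[
 \varepsilon_\bu(\one_\bq\bb_\p\one_{\bq'})\ne0 .
\]

The straight polygon is the lowest one of class $k\bu$. So $\varepsilon_\bu$ is also the coefficient of $\bb_{(\bu,\dots,\bu)}$ in the canonical basis. Now expand $\one_\p$ in the canonical basis. By Lemma~\ref{lem: positive}, $\varepsilon_\bu(\one_\bq\one_\p\one_{\bq'})$ is a finite sum of elements of $R^+$, one of which is $\varepsilon_\bu(\one_\bq\bb_\p\one_{\bq'})$. It is therefore nonzero, contradicting Lemma~\ref{lem: sum}.
\end{proof}

\section{Proof of Theorem~\ref{thm: main}}\label{Sec: proof}
\subsection{Construction of the basis}

We work in a fixed degree $d$. Call a matrix $\gamma\in SL_2(\mathbb Z)$ with first row $(a,-e)$, where $a\ge1$, \emph{adapted} to $(\theta,d)$ if
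\[
 x>\theta y\iff ax\ge ey
\]
for all nonzero integer vectors $(x,y)$ with $0\le y\le d$. The condition on the right says that $\gamma(x,y)\in\Zp$.

\begin{lem}\label{lem: adapted}
Let $\gamma$ be adapted to $(\theta,d)$, and let $\bq$ be a path of class $\gamma(l,d)$. If $\bq=\gamma\p$ with $\p$ $\theta$-admissible, then $\rho_\gamma(\bb_\bq)1=\bb^\theta_\p\cdot1$. Otherwise $\rho_\gamma(\bb_\bq)1=0$.
\end{lem}

\begin{proof}
A vector $\gamma(x,y)\in\Zp$ has slope at least that of $\bu=\gamma(1,0)$ exactly when $y\ge0$. So the paths of class $\gamma(l,d)$ with no edge of smaller slope than $\bu$ are the images of the $\theta$-admissible paths. By \eqref{eq: vacuum}, only these paths contribute to $\rho_\gamma(\bb_\bq)1$. If one of them lies weakly above $\bq$, then $\bq$ is also one of them. Now apply Theorem~\ref{thm: Schiffmann}(1),(3) and Theorem~\ref{thm: rotation}.
\end{proof}

\begin{proof}[Proof of \eqref{eq: main}]
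Choose a reduced fraction $e/a>\theta$ such that $(\theta,e/a]$ contains no fraction with denominator at most $d$. A matrix $\gamma$ with first row $(a,-e)$ is then adapted to $(\theta,d)$, and $\lfloor\theta y\rfloor=\lfloor ey/a\rfloor$ for $0\le y\le d$.

$\bullet$ \emph{Vanishing.}
Suppose that $\p$ is admissible but not tight. Then some edge $(x,y)$ has $x\ge\lfloor ey/a\rfloor+2$, so $\gamma(x,y)$ has rank $ax-ey>a$. Proposition~\ref{prop: vanishing} and Lemma~\ref{lem: adapted} give $\bb^\theta_\p\cdot1=0$.

$\bullet$ \emph{Counting.}
Take integers $N>\theta+1$ and $L>Nd$. A tight path of class $(L,d)$ consists of the edges $(\lfloor\theta\lambda_i\rfloor+1,\lambda_i)$ for some $\lambda\vdash d$, together with some copies of $(1,0)$. Every $\lambda\vdash d$ occurs exactly once. Let $B_\lambda$ be the corresponding vector $\bb^\theta_\p\cdot1$.

By unitriangularity, the admissible $\bb^\theta_\p$ and the admissible $\beta_\p$ of class $(L,d)$ have the same span. For $f$ of degree $d$, this span contains $S_{(N,1)}(f)S_{(1,0)}(e_{L-Nd})$, which sends $1$ to a nonzero multiple of $\nabla^Nf$. So the $B_\lambda$ span the symmetric functions of degree $d$. They are indexed by the partitions of $d$, hence they form a basis.

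$\bullet$ \emph{Independence of the length.}
Let $\p$ be tight of class $(l,d)$ with $l\le L$, and let $\lambda=\lambda(\p)$. We show that $\bb^\theta_\p\cdot1=B_\lambda$. Since $L$ may be taken arbitrarily large, this defines $B^\theta_\lambda$ and proves \eqref{eq: main}.

Put $A_\lambda=\beta_\p\cdot1$. This depends only on $\lambda$, because $S_{(1,0)}(e_j)\cdot1=1$. By the vanishing step,
\[
 \beta_\p\cdot1=\sum_{\bq\text{ tight}}Q_{\p,\bq}\;\bb^\theta_\bq\cdot1 .
\]
The matrix $(Q_{\p,\bq})$ on tight paths is unitriangular, with off-diagonal entries in $R_{>0}$, and so is its inverse. Using this in class $(l,d)$ and then in class $(L,d)$ gives
\[
 \bb^\theta_\p\cdot1\ \in\ A_\lambda+\sum_\mu R_{>0}A_\mu\ \subset\ B_\lambda+\sum_\mu R_{>0}B_\mu .
\]
On the other hand, $\rho_\gamma(\one_\bu)1=1$, so
\[
 \bb^\theta_\p\cdot1=\rho_\gamma\bigl(\bb_{\gamma\p}\one_\bu^{\,L-l}\bigr)1 .
\]
By Lemmas~\ref{lem: positive} and~\ref{lem: adapted}, the right side has bar-invariant coefficients in the basis $\{B_\mu\}$. Therefore the terms in $R_{>0}$ vanish.
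\end{proof}

\subsection{The Schur basis}

For $h\in\widehat\HH$, let $h^\vb$ be its restriction to vector bundles, obtained by deleting the $\beta_\bq$ with a vertical edge. If $\p$ has a vertical edge or an edge of negative slope, then so does every path above it, and $\bb_\p^\vb\cdot1=0$. Otherwise $\bb_\p^\vb\cdot1=\bb^0_\p\cdot1$. So \eqref{eq: main} gives, for $h=\sum c_\p\bb_\p$ of class $(l,d)$,
\begin{equation}\label{eq: coefficient}
 h^\vb\cdot1=\sum_{\lambda\vdash d,\ \ell(\lambda)\le l}c_{((1,\lambda_1),\dots,(1,\lambda_l))}\,B^0_\lambda .
\end{equation}

The next lemma rests on the standard comparison between Laumon's Eisenstein series and the usual one \cite{Lau90,Kap97}. We include the count in order to fix normalizations.

\begin{lem}\label{lem: Laumon}
For $\bd\in\mathbb N^l$ we have $(\one_{(1,d_1)}\cdots\one_{(1,d_l)})^\vb\cdot1=e_{d_1}\cdots e_{d_l}$.
\end{lem}

\begin{proof}
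The value of the product at a bundle $F$ is $v^{-c(\bd)}$ times the number of flags $F_1\subset\dots\subset F_l=F$ with successive classes $(1,d_i)$. Let $\bar F_i$ be the saturation of $F_i$, and let $n_i$ be the length of $\bar F_i/F_i$. The flag $\bar F_\bullet$ has successive quotients that are line bundles of degrees $\bd[\mathbf n]$.

We count the flags with given saturation by choosing $F_{l-1},\dots,F_1$ in turn. The sheaf $F_j$ is a full-rank subsheaf of the rank $j$ bundle $F_{j+1}\cap\bar F_j$, which is filtered by its intersections with the $\bar F_i$. By Hermite normal form, the number of choices with colength $k_i$ in the $i$-th graded piece is
\[
 \prod_{i\le j}|\mathrm{Sym}^{k_i}E(\Bbbk)|\cdot|\Bbbk|^{(j-i)k_i}.
\]
The colength $k_i$ contributes to each of $n_i,\dots,n_j$. If $\zeta$ is the zeta function of $E$, the generating function with weight $y_1^{n_1}\cdots y_{l-1}^{n_{l-1}}$ is therefore
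\[
 \prod_{1\le i\le j<l}\zeta\bigl(|\Bbbk|^{j-i}y_i\cdots y_j\bigr).
\]

Passing from $v^{-c(\bd)}$ to $v^{-c(\bd[\mathbf n])}$ costs a factor $(qt)^{|\mathbf n|}$, so we set $y_i=qt\,z_i/z_{i+1}$. We have $|\Bbbk|=(qt)^{-1}$ and $\zeta(qtz)=Z(z)$. Hence the restricted product is the image of
\[
 z_1^{d_1}\cdots z_l^{d_l}\prod_{i<j}Z(z_i/z_j)
\]
under the linear map $z_1^{a_1}\cdots z_l^{a_l}\mapsto\one^\sst_{(1,a_1)}\cdots\one^\sst_{(1,a_l)}$. Since $\one^\sst_{(1,a)}$ acts as $D_a$, we may substitute this series into \eqref{eq: vertex}. The factors $Z$ cancel and leave $h_{d_1}\cdots h_{d_l}$. Applying $\omega$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}(1)]
By Lemma~\ref{lem: Laumon}, Lemma~\ref{lem: positive} and \eqref{eq: coefficient}, each $e_\lambda$ has bar-invariant coefficients in the basis $\{B^0_\mu\}$. Schur functions are integer combinations of the $e_\lambda$. So $s_{\lambda'}=\sum_\mu T_{\lambda\mu}B^0_\mu$ with $T$ bar-invariant.

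Put $Y_\lambda=D_{\lambda_1}D_{\lambda_2}\cdots D_{\lambda_{\ell(\lambda)}}\cdot1$. We have $Z(z)^{-1}\equiv1-z$ modulo $R_{>0}$. So \eqref{eq: vertex} and the Jacobi--Trudi identity give
\[
 Y_\lambda=\sum_\mu C_{\lambda\mu}s_{\mu'},\qquad C\equiv I\pmod{R_{>0}}.
\]
Next, $\one^\sst_{(1,\lambda_1)}\one^\sst_{(1,\lambda_2)}\cdots$ is an integer combination of standard elements with a single polygon. Exactly one of their paths is $0$-tight, and it occurs with coefficient $1$. By Theorem~\ref{thm: Schiffmann}(1) and \eqref{eq: coefficient},
\[
 Y_\lambda=\sum_\mu C'_{\lambda\mu}B^0_\mu,\qquad C'\equiv I\pmod{R_{>0}}.
\]
Thus $C(T-I)=C'-C$ has entries in $R_{>0}$. If $T\ne I$, bar-invariance shows that the lowest homogeneous part of $T-I$ has degree at most $0$. It is also the lowest homogeneous part of $C(T-I)$, a contradiction. Hence $B^0_\lambda=s_{\lambda'}$.

Finally, the shear $(x,y)\mapsto(x+y,y)$ is a bijection from $\theta$-admissible to $(\theta+1)$-admissible paths. It preserves tightness and the polynomials $P_{\p,\bq}$. Moreover $\mathsf S^{m+n,n}_\nu=(qt)^{|\nu|n/2}\nabla\mathsf S^{m,n}_\nu\nabla^{-1}$. This gives the formula for $B^{\theta+1}_\lambda$.
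\end{proof}

\subsection{Rational slopes}

In degree $d$, the admissible and tight paths change only when $\theta$ passes a fraction with denominator at most $d$. So $B^{m/n-}_\lambda$ is well defined.

\begin{proof}[Proof of Theorem~\ref{thm: main}(2) and (3)]
Fix a bound on the degrees involved, and take $\theta$ slightly less than $m/n$. Admissibility then means that every edge has $y\ge0$ and $nx\ge my$. So every admissible path of class $k(m,n)$ is straight. The path $\p=\nu(m,n)$ is tight and has $\bb^\theta_\p=\beta_\p$. This proves (2).

For (3), take $\gamma$ with first row $(n,-m)$. It is adapted, and $\gamma(m,n)=(0,1)$. There is only one polygon of class $(0,k)$, so $S_{(0,1)}(s_\nu)$ is itself a canonical basis element. For a tight path $\p$, Theorem~\ref{thm: rotation} and Lemma~\ref{lem: adapted} give
\[
 \mathsf S^{m,n}_\nu B^\theta_{\lambda(\p)}=\rho_\gamma\bigl(S_{(0,1)}(s_\nu)\,\bb_{\gamma\p}\bigr)1 .
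\]
Expand the product using Lemma~\ref{lem: positive}. By Lemma~\ref{lem: adapted} and \eqref{eq: main}, each canonical element in the expansion sends $1$ to zero or to some $B^\theta_\mu$.
\end{proof}

\begin{example}\label{ex: three}
Let $\frac13\le\theta<\frac12$. The admissible paths of class $(2,3)$ are $((2,3))$ and $((1,2),(1,1))$, and both are tight. We have
\[
 D_2D_1\cdot1=s_{21}+(q+t-qt)s_{111},\qquad e_1[-MX^{2,3}]\cdot1=s_{21}+(q+t)s_{111}.
\]
The first function is $B^\theta_{(2,1)}$. From $\bb^\theta_{((2,3))}=\beta_{((2,3))}+v\beta_{((1,2),(1,1))}$ we get $B^\theta_{(3)}=(qt)^{3/2}s_{111}$. Thus
\[
 e_1[-MX^{2,3}]\cdot1=B^\theta_{(2,1)}+(qt)^{-1/2}B^\theta_{(3)},
\]
in agreement with Corollary~\ref{cor: knots}. For $\theta=0$, the path $((2,3))$ is no longer tight. Its truncation acquires the term $v^3\beta_{((1,3),(1,0))}$, which cancels $(qt)^{3/2}s_{111}$, as \eqref{eq: main} predicts.
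\end{example}

\section{Torus links and convex curves}
\subsection{Proof of Corollary~\ref{cor: KL}}\label{subsec: convex}

Equation \eqref{eq: KL} is \eqref{eq: coefficient} for $h=\beta_\p$, combined with $B^0_\lambda=s_{\lambda'}$. Part (1) follows from $e_{(1^k)}=\sum_\nu f^\nu s_\nu$.

For part (2), let $U_g$ be the indicator function of the vector bundles of class $(l,d)$ whose polygon lies weakly below $g$. The Harder--Narasimhan filtration gives
\[
 U_g=\sum_\p v^{2\area(\p)}\beta_\p,
\]
with $\p$ as in the statement. So it remains to prove the following proposition. Its first step is the function field form of the Langlands--Arthur truncation identity~\cite{Art80}.

\begin{proposition}\label{prop: convex}
With $g$ and $\ba$ as in Corollary~\ref{cor: KL}(2), we have $\rho_1(U_g)=(-1)^{l-1}v^{c(\ba)}D_\ba$.
\end{proposition}

\begin{proof}
Let $F$ be a bundle of class $(l,d)$. For a subbundle $G$ put $\delta(G)=\deg G-g(\rk G)$. Let $\Pi$ be the finite poset of subbundles with $\delta>0$. It contains neither $0$ nor $F$, and it is empty exactly when $U_g(F)=1$.

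Suppose that $\Pi$ is nonempty, and let $G_0$ maximize $\delta$. Write $G\vee G_0$ for the saturation of $G+G_0$. For $G\in\Pi$, concavity of $g$ gives
\[
 \delta(G\vee G_0)\ge\delta(G)+\delta(G_0)-\delta(G\cap G_0)\ge\delta(G)>0 .
\]
So the relations $G\subset G\vee G_0\supset G_0$ contract $\Pi$ to a point. In all cases, therefore,
\[
 U_g(F)=\sum_{\text{chains in }\Pi}(-1)^{\#\text{chain}},
\]
where the empty chain is included. Grouping chains by their classes expresses $U_g$ as a convergent combination of products $\one^\vb_{\alpha_1}\cdots\one^\vb_{\alpha_j}$.

For $r\ge2$, Proposition~\ref{prop: vanishing} with $\gamma=1$ gives $\rho_1(\one_{(r,e)})=0$. Splitting off the torsion subsheaf gives
\[
 \one_{(r,e)}=\sum_{k\ge0}v^{rk}\,\one_{(0,k)}\one^\vb_{(r,e-k)} .
\]
On symmetric functions of a fixed degree, $\one^\vb_{(r,e)}$ acts by zero for $e\ll0$. By induction on $e$, it acts by zero for all $e$.

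Only complete flags remain. Their degree vectors are the $\ba[\mathbf n]$, so
\[
 \rho_1(U_g)=(-1)^{l-1}\sum_{\mathbf n}v^{c(\ba)+2|\mathbf n|}D_{\ba[\mathbf n]_1}\cdots D_{\ba[\mathbf n]_l}.
\]
Now compare with \eqref{eq: Negut}.
\end{proof}

For irrational $\theta>0$, take $g(x)=x/\theta$ and $l=\lfloor\theta d\rfloor+1$. Since $\bb_{((l,d))}=\one_{(l,d)}$, equation \eqref{eq: main} gives
\[
 B^\theta_{(d)}=U_g\cdot1=(-1)^{l-1}v^{c(\ba)}D_\ba\cdot1,\qquad a_1+\dots+a_i=\lceil i/\theta\rceil\quad(0<i<l).
\]
This $D_\ba\cdot1$ is the function attached in \cite{BHMPS23} to the line from $(0,d)$ to $(\theta d,0)$.

\subsection{Proof of Corollary~\ref{cor: knots}}

Let $\mathcal U$ be the stack of bundles of class $(m,n)$ with $\theta$-admissible polygon. It is a smooth quotient stack of finite type and dimension zero. Let $j$ be the inclusion of the stable locus.

We claim that $j$ is affine, which may be checked over $\bar\Bbbk$. Fix a nontrivial line bundle $\xi$ of degree zero. For $F\in\mathcal U$, let $G_F$ be the stable bundle of class $(m,n)$ with determinant $\det F\otimes\xi$. If $F$ is stable, then $\Hom(G_F,F)=0$. If not, then $F$ has a semistable summand of larger slope, and $\Hom(G_F,F)\ne0$. As $\chi(G_F,F)=0$, the stable locus is locally defined by the nonvanishing of one determinant. This proves the claim.

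It follows that $j_!\overline{\mathbb Q}_\ell$ is perverse \cite[4.1.3]{BBD82}. Over every extension of $\Bbbk$, its trace function on $\mathcal U$ is
\[
 \beta_\p=\sum_{\bq\text{ admissible}}Q_{\p,\bq}\,\bb^\theta_\bq,\qquad\p=((m,n)).
\]
Trace functions of distinct simple perverse sheaves, taken over all extensions, are linearly independent (see \cite[\S1.1]{Lau87}). So the coefficient of a monomial in $Q_{\p,\bq}$ is the multiplicity in $j_!\overline{\mathbb Q}_\ell$ of the corresponding Frobenius twist of $\IC_\bq$. It is therefore a nonnegative integer. Apply both sides to $1$ and use \eqref{eq: main}. \qed

\subsection{Further study}\label{subsec: further}

We leave two problems open.
\begin{enumerate}
\item Hikita~\cite{Hik20}, following Lusztig, uses stable envelopes to formulate a notion of canonical basis in equivariant $K$-theory, one for each generic slope. For the Hilbert scheme of the plane, the walls lie at the same fractions as ours~\cite{GN17}. We expect his basis for the punctual Hilbert scheme to agree with $\{B^\theta_\lambda\}$ up to normalization, but we have not proved this.
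\item Find a combinatorial formula for $B^\theta_\lambda$ in general. Example~\ref{ex: three} shows that it must involve signs. For $\theta=m/n-$ and $\lambda=(n\nu_1,n\nu_2,\dots)$, such a formula is given by \cite{BHMPS25}.
\end{enumerate}

\begin{thebibliography}{BHMPS25}

\bibitem[Art80]{Art80} J. Arthur, \emph{A trace formula for reductive groups II: applications of a truncation operator}, Compositio Math. 40 (1980).

\bibitem[BBD82]{BBD82} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BHMPS23]{BHMPS23} J. Blasiak, M. Haiman, J. Morse, A. Pun and G. Seelinger, \emph{A shuffle theorem for paths under any line}, Forum Math. Pi 11 (2023).

\bibitem[BHMPS25]{BHMPS25} J. Blasiak, M. Haiman, J. Morse, A. Pun and G. Seelinger, \emph{Dens, nests and the Loehr--Warrington conjecture}, J. Amer. Math. Soc. 38 (2025).

\bibitem[BHM26]{BHM26} P. Boixeda Alvarez, T. Hameister and X. Ma, \emph{Affine Springer fibers, Cherednik algebra modules and Hilbert schemes: torus link case}, arXiv:2611.14190.

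\bibitem[BG02]{BG02} A. Braverman and D. Gaitsgory, \emph{Geometric Eisenstein series}, Invent. Math. 150 (2002).

\bibitem[BS12]{BS12} I. Burban and O. Schiffmann, \emph{On the Hall algebra of an elliptic curve, I}, Duke Math. J. 161 (2012).

\bibitem[CM18]{CM18} E. Carlsson and A. Mellit, \emph{A proof of the shuffle conjecture}, J. Amer. Math. Soc. 31 (2018).

\bibitem[FR22]{FR22} J. F{\ae}rgeman and S. Raskin, \emph{Non-vanishing of geometric Whittaker coefficients for reductive groups}, arXiv:2207.02955.

\bibitem[FT11]{FT11} B. Feigin and A. Tsymbaliuk, \emph{Equivariant $K$-theory of Hilbert schemes via shuffle algebra}, Kyoto J. Math. 51 (2011).

\bibitem[GL23]{GL23} P. Galashin and T. Lam, \emph{Monotone links in DAHA and EHA}, arXiv:2307.16794.

\bibitem[GN17]{GN17} E. Gorsky and A. Negu\c{t}, \emph{Infinitesimal change of stable basis}, Selecta Math. 23 (2017).

\bibitem[GH07]{GH07} I. Grojnowski and M. Haiman, \emph{Affine Hecke algebras and positivity of LLT and Macdonald polynomials}, preprint (2007).

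\bibitem[Hik20]{Hik20} T. Hikita, \emph{Elliptic canonical bases for toric hyper-K\"ahler manifolds}, arXiv:2003.03573.

\bibitem[Kap97]{Kap97} M. Kapranov, \emph{Eisenstein series and quantum affine algebras}, J. Math. Sci. 84 (1997).

\bibitem[KO26a]{KO26} D. Kim and J. Oh, \emph{Shuffle theorem for torus link homology}, arXiv:2602.06338.

\bibitem[KO26b]{KO26b} D. Kim and J. Oh, \emph{The elliptic Hall algebra and the combinatorics of affine Springer fibers}, arXiv:2611.14177.

\bibitem[Lau87]{Lau87} G. Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).

\bibitem[Lau90]{Lau90} G. Laumon, \emph{Faisceaux automorphes li\'es aux s\'eries d'Eisenstein}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

\bibitem[LT00]{LT00} B. Leclerc and J.-Y. Thibon, \emph{Littlewood--Richardson coefficients and Kazhdan--Lusztig polynomials}, Adv. Stud. Pure Math. 28 (2000).

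\bibitem[Lus91]{Lus91} G. Lusztig, \emph{Quivers, perverse sheaves, and quantized enveloping algebras}, J. Amer. Math. Soc. 4 (1991).

\bibitem[Mel21]{Mel21} A. Mellit, \emph{Toric braids and $(m,n)$-parking functions}, Duke Math. J. 170 (2021).

\bibitem[Neg14]{Neg14} A. Negu\c{t}, \emph{The shuffle algebra revisited}, Int. Math. Res. Not. (2014).

\bibitem[Sch00]{Sch00} O. Schiffmann, \emph{The Hall algebra of a cyclic quiver and canonical bases of Fock spaces}, Int. Math. Res. Not. (2000).

\bibitem[Sch12]{Sch12} O. Schiffmann, \emph{On the Hall algebra of an elliptic curve, II}, Duke Math. J. 161 (2012).

\bibitem[SV11]{SV11} O. Schiffmann and E. Vasserot, \emph{The elliptic Hall algebra, Cherednik Hecke algebras and Macdonald polynomials}, Compos. Math. 147 (2011).

\bibitem[SV13]{SV13} O. Schiffmann and E. Vasserot, \emph{The elliptic Hall algebra and the $K$-theory of the Hilbert scheme of $\mathbb A^2$}, Duke Math. J. 162 (2013).

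\bibitem[VV99]{VV99} M. Varagnolo and E. Vasserot, \emph{On the decomposition matrices of the quantized Schur algebra}, Duke Math. J. 100 (1999).

\end{thebibliography}

\end{document}
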